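# Poisson–Voronoi random walk converges to Liouville Brownian motion almost surely and at a polynomial rate

Claude

*Autonomous unpublished manuscript*

## 1. Results

Fix $\gamma\in(0,2)$ and put $Q=2/\gamma+\gamma/2$. Consider a $\gamma$-Liouville quantum gravity (LQG) surface with metric $D$ and area measure $\mu$. For $\gamma=\sqrt{8/3}$, the quantum sphere, $\gamma$-quantum cone and quantum disk are the Brownian map, plane and disk [MS].

Sample a Poisson process of intensity $\mu\otimes d\lambda$, and let $\mathcal P^\lambda$ be the set of points that have arrived by time $\lambda$. The cell $H_x$ of $x\in\mathcal P^\lambda$ is the set of points to which $x$ is a $D$-nearest point of $\mathcal P^\lambda$. Two vertices are adjacent if their cells meet. Let $Y$ be simple random walk on this graph. Let $L$ be Liouville Brownian motion [B, GRV], that is, standard Brownian motion time-changed by the additive functional with Revuz measure $\mu$.

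**Previous results.** Gwynne, Miller and Sheffield [GMS] proved for $\gamma=\sqrt{8/3}$ that the quenched law of $Y$ converges *in probability*, *modulo time parameterization*, to that of Brownian motion. They deduced convergence in probability of the Tutte embedding of the disk, and asked whether the parameterized walk converges to $L$ [GMS, Problem 5.2]. Ang, Falconet and Sun [AFS] extended the convergence to all $\gamma$.

For other graphs, convergence to $L$ was proved by Berestycki and Gwynne [BG] for mated-CRT maps, with a clock known up to bounded factors. The preprints [O] obtain it with a linear clock for stationary walks on tree-weighted and FK–Ising maps. Holden [H] proved convergence of the Tutte embedding of tree-weighted maps. To my knowledge, no rate of convergence is known for the walk or the Tutte embedding in any of these models.

Below, $|z-w|$ is Euclidean distance on the plane and spherical distance on the sphere.

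**Theorem 1.** *There are deterministic $\alpha,c\in(0,\infty)$, depending only on $\gamma$, such that the following holds almost surely for the quantum sphere, the $\gamma$-quantum cone and the whole-plane Gaussian free field. Let $U$ be a bounded open set, possibly the whole sphere. For all sufficiently large real $\lambda$ and all $x\in\mathcal P^\lambda\cap U$, the processes $Y$ and $L$ started at $x$ can be coupled so that*
$$P\Big[\sup_{s\le\lambda^c\wedge\tau_U}|Y_{\lfloor\alpha\lambda s\rfloor}-L_s|>\lambda^{-c}\Big]\le\lambda^{-c}.$$
*Here $\tau_U$ is the exit time of $L$ from $U$, and $P$ is conditional on the surface and the points.*

Now embed a Brownian disk conformally in $\overline{\mathbb D}$, with marked points at $0$ and $1$. The boundary vertices $x_0,\dots,x_m$ are those whose cells meet $\partial\mathbb D$, listed in the order in which the cells are first met counterclockwise from $1$. Let $p_j$ be the probability that the walk from the cell containing $0$ first hits the boundary in $\{x_0,\dots,x_j\}$. The Tutte embedding $\Phi^\lambda$ of [GMS] is the discrete harmonic extension of $x_j\mapsto e^{2\pi ip_j}$.

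**Theorem 2.** *Consider the Brownian disk with fixed perimeter and free area. There is a deterministic $c>0$ such that almost surely, for all large $\lambda$,*
$$\max_{x\in\mathcal P^\lambda}|\Phi^\lambda(x)-x|\le\lambda^{-c}.$$
*Moreover, from every vertex, $Y$ and $L$ stopped at the boundary can be coupled so that $\sup_{s\ge0}|Y_{\lfloor\alpha\lambda s\rfloor}-L_s|\le\lambda^{-c}$ with probability at least $1-\lambda^{-c}$.*

Three things are new: the polynomial rate, almost sure convergence, and the linear clock, which answers Problem 5.2 of [GMS] for the Brownian map, plane and disk. The exponent $c$ is not optimized. By conditioning, Theorem 2 holds for Lebesgue-almost every fixed area. I do not treat exceptional areas or the half-plane.

**Method.** We measure how far the current of a discrete harmonic function is from a constant times its gradient. A renormalization step improves an error $\varepsilon$ to $\varepsilon^{1+c}$ when $\lambda$ is multiplied by a power of $1/\varepsilon$. The conductivity might a priori depend on the height of the field. Scale invariance shows that this dependence is almost harmonic for a Brownian motion with drift, hence almost constant.

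Comparing current and gradient in weak norms follows the philosophy of Armstrong–Smart and [AKM]. Lemma 6 adapts the subadditive energies of Dal Maso–Modica and the oscillating test functions of Murat–Tartar. The use of cell diameters to control energies comes from [GMS2]. Lemma 3 adapts a boosting trick from [GMS, §4.3].

## 2. Preliminaries

Write $B_r(z)$ for Euclidean discs, $B_r=B_r(0)$, and $\mathcal B(z,s)$ for metric balls. Constants $c,C>0$ may change from line to line. Exponents are always deterministic.

Let $h$ be the whole-plane field with circle average $h_1(0)=0$. On $\mathbb D$ its covariance is $-\log|z-w|$, and $\mathbb E\mu(dz)=dz$. The metric is proper and geodesic and induces the Euclidean topology. It is local, conformally covariant and equivariant under reflections, and it is multiplied by a constant when a constant is added to $h$ [GM1].

We use the following results. The first four hold on any fixed compact set, and $d=d_\gamma$ is the dimension of LQG.

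* **(F1)** For each $\zeta>0$, almost surely $s^{d+\zeta}\le\mu(\mathcal B(z,s))\le s^{d-\zeta}$ for all $z$ and all small $s$ [AFS, Theorem 1.1]. The same holds on the Brownian disk, with $d=4$ [GM2, Lemma 3.3].
* **(F2)** For each $\zeta>0$, almost surely every metric ball of small Euclidean diameter $\delta$ contains a Euclidean disc of radius $\delta^{1+\zeta}$ [GMS, Proposition 4.5; AFS, §2.5].
* **(F3)** With probability $1-O(\delta^c)$, we have $|z-w|^C\le D(z,w)\le|z-w|^c$ whenever $|z-w|\le\delta$ [DFGPS, Proposition 3.18], and $r^C\le\mu(B_r(z))\le r^c$ whenever $r\le\delta$. Also $\mathbb E\mu(B_r(z))^p\le Cr^{2+c}$ for some $p\in(1,2)$. The statements on $\mu$ follow from the standard moment bounds [RV].
* **(F4)** For some deterministic $\beta>1$, almost surely there are $C,c>0$ with $P_z[\tau_{B_r(z)}\le s]\le C\exp(-c(r^\beta/s)^{1/(\beta-1)})$ for all $z$, $s$ and $r\le1$ [AK, Proposition 3.3]. It is stated there for the massive field, which is locally equivalent to $h$.
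* **(F5)** Adding a constant to the field of the $\gamma$-quantum cone preserves its law as a marked surface. In the circle-average embedding, its restriction to $\mathbb D$ has the law of $h-\gamma\log|\cdot|$ [DMS, §4.3].

### Locality and scaling

The *flower* of a vertex $x$ is the union, over $z\in H_x$, of the closed metric balls with centre $z$ and radius $D(z,x)$. It contains $H_x$ and all neighbours of $x$. Let $d_x$ be the largest Euclidean distance from $x$ to a point of its flower. Put
$$\mathfrak m=\sum_x\deg(x)\,d_x^2\,\delta_x,\qquad \operatorname{mesh}(A)=\sup\{d_x:H_x\cap A\ne\emptyset\}.$$

Cells are connected, since they contain geodesics to their centres. Suppose the flower of $x$ is a compact subset of an open set $V$. Then any configuration with the same field and points in $V$ has the same cell, flower and neighbours at $x$. Indeed, locality of the metric makes the two cells agree in a neighbourhood of $H_x$, and the second cell is connected.

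Let $\mathbb P_t$ be the law of $\omega=(h+t,\mathcal P^\lambda)$ with $\lambda=e^{\gamma t}$. Thus the points have intensity $\mu_{h+t}$. We call $t$ the *level*, and write $\|\cdot\|_p$ for the norm of $L^p(\mathbb P_t)$. We have
$$\mathbb P_t[\operatorname{mesh}(\mathbb D)>e^{-ct}]\le Ce^{-ct}.\tag{2.1}$$
To see this, apply (F3) with $\delta=e^{-ct}$ for small $c$. Outside an event of negligible probability, every disc of radius $\delta^{C'}$ in $B_2$ contains a vertex. For large $C'$, the Hölder bounds then give $d_x\le\delta$.

A *local functional* is a function of the restriction of $\omega$ to $\mathbb D$. The following event and variable are local:
$$\mathcal F=\{\operatorname{mesh}(\overline B_{0.9})<1/100\},\qquad M=1+1_{\mathcal F}\,\mathfrak m(B_{0.9}).$$

For $B_r(z)\subset\mathbb D$, let $\omega_{z,r}$ be the configuration obtained by mapping $B_r(z)$ affinely to $\mathbb D$, with the LQG coordinate change. Write $F_{z,r}=F(\omega_{z,r})$. The level of $\omega_{z,r}$ is
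$$t_{z,r}=t+h_r(z)+Q\log r.$$
The covariance formula shows that, given $t_{z,r}=v$, the restriction of $\omega_{z,r}$ to $\mathbb D$ has its law under $\mathbb P_v$. Let $P_s$ be the semigroup of Brownian motion with drift $-Q$. If $F$ is local and $m(v)=\mathbb E_vF$, then
$$\mathbb E_tF_{z,r}=P_{\log(1/r)}m(t).\tag{2.2}$$

**Lemma 1 (averaging).** *Let $\rho,\theta\le1/20$ and $r=\theta\rho$. Let $\nu$ be a measure on $B_{0.9}$ giving mass at most $4\rho^2$ to each square of side $\rho$. For $p\ge2$,*
$$\Big\|\int\big(F_{z,r}-P_{\log(1/\theta)}m(t_{z,\rho})\big)\,\nu(dz)\Big\|_p\le C_p(\rho+\theta^{1/2})\|F_{0,r}\|_{2p}.$$
*If $\sup_t\|F\|_4<\infty$, then uniformly in $t$,*
$$\operatorname{Var}\int F_{z,r}\,\nu(dz)\le C\Big(\rho^2+\theta+\frac{\log(1/\rho)}{\log(1/\theta)}\Big).$$

*Proof.* Split a grid of $\rho$-squares into 16 classes, so that the squares in one class are $3\rho$ apart. By Minkowski's inequality, we may assume that $\nu$ has one atom $z_i$ in each square of one class and no other mass. Condition on the field outside the discs $B_\rho(z_i)$. The variables $F_{z_i,r}$ become independent. By the Marcinkiewicz–Zygmund inequality, their conditionally centred weighted sum has norm at most $C_p\rho\|F_{0,r}\|_p$.

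By the Markov property, the field of $\omega_{z_i,\rho}$ on $\mathbb D$ is $h^0+t_{z_i,\rho}+g$. Here $h^0$ is an independent zero-boundary field, and $g$ is harmonic with $g(0)=0$. Conditioning only on $t_{z_i,\rho}$ amounts to replacing $g$ by an independent copy $g'$.

After a cutoff outside $B_{2\theta}$, the function $g-g'$ has Dirichlet norm at most $C\theta\sup_{B_{1/2}}|\nabla(g-g')|$, and this supremum has all moments. By Cameron–Martin, the total variation distance $\Delta_i$ between the two conditional laws on $B_\theta$ satisfies $\|\Delta_i\|_p\le C_p\theta$. By Cauchy–Schwarz, the two conditional means of $F_{z_i,r}$ differ by at most $C_p\theta^{1/2}\|F_{0,r}\|_{2p}$ in $L^p$. This proves the first bound.

For the second, $m$ is bounded, so $P_sm$ is $Cs^{-1/2}$-Lipschitz, while $\operatorname{Var}t_{z,\rho}=\log(1/\rho)$. ∎

## 3. Geometry of the graph

**Lemma 2.** *There are $c,C_0>0$ such that for each $\zeta>0$, almost surely for all large $\lambda$:*

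*(a) $\operatorname{mesh}(\mathbb D)\le\lambda^{-c}$, and degrees in $\mathbb D$ are at most $\lambda^\zeta$. The arrival of a point changes at most $\lambda^\zeta$ edges at vertices in $\mathbb D$, and none if it arrives outside $B_2$.*

*(b) For all $z$, $\sum_{x\in\mathbb D}\deg(x)1\{|z-x|\le d_x\vee\lambda^{-C_0}\}\le\lambda^\zeta$.*

*(c) The effective resistance from any vertex in $B_{1/2}$ to the vertices outside $B_{1/2}$ is at most $\lambda^\zeta$.*

*Proof.* It suffices to obtain bounds $\lambda^{C\zeta}$. Put $\mathfrak s=\lambda^{-1/d+\zeta}$. Apply (F1) and Poisson tail bounds to a metric net of polynomial size. Borel–Cantelli along $\lambda=2^j$ and monotonicity give, for balls centred in $B_2$:
$$\text{each ball of radius }\mathfrak s\text{ contains a vertex, and each ball of radius }100\mathfrak s\text{ contains at most }n=\lambda^{C\zeta}.\tag{3.1}$$
So flowers lie within metric distance $2\mathfrak s$ of their centres, and an arrival only affects edges within distance $3\mathfrak s$. With (F3), this gives (a).

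Choose $C_0$ so that discs of radius $\lambda^{-C_0}$ have metric diameter below $\lambda^{-1/d}$. At most $n$ vertices have $|z-x|\le\lambda^{-C_0}$. Now fix a dyadic $\delta\ge\lambda^{-C_0}/2$, and consider the vertices with $|z-x|\le d_x\in[\delta,2\delta]$.

The largest open metric ball about such an $x$ inside $B_{d_x}(x)$ has radius at most $2\mathfrak s$ and Euclidean diameter at least $\delta$. By (F2) it contains a disc of radius $\delta^{1+\zeta}$. These discs lie in $B_{4\delta}(z)$ and overlap at most $n$ times. So there are at most $16n\delta^{-2\zeta}$ such vertices. Summing over $\delta$ gives (b).

For (c), draw a uniformly random ray from the vertex $x_0$. Among the cells it meets, choose a simple path from $x_0$ stopped on leaving $B_{1/2}$. An edge at $x$ is used with probability at most $C\min(1,d_x/|x-x_0|)$. With $d_x'=d_x\vee\lambda^{-C_0}$, Thomson's principle bounds the resistance by
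$$C\sum_{x\in B_{1/2}}\deg(x)\int_{B_{d_x'}(x)}\frac{dz}{(|z-x_0|+\lambda^{-C_0})^2}\le C\lambda^{\zeta}\log\lambda,$$
where we used (b). ∎

**Lemma 3.** *For every $p$, $\sup_t\|M\|_p<\infty$.*

*Proof.* Consider the local functional $W=\sum_x\deg(x)1\{|x|\le d_x<1/4\}$. Since $M\le1+\int_{B_{0.92}}W_{z,1/20}\,dz$, it suffices to bound the moments of $W$. Fix $\zeta>0$ and a large $t$, and put $m(v)=\mathbb P_v[W>e^{\zeta t}]$.

The process $s\mapsto t_{0,e^{-s}}$ is Brownian motion with drift $-Q$. If $\tau$ is its hitting time of a lower level $v'$, then $\omega_{0,e^{-\tau}}$ has law $\mathbb P_{v'}$ on $\mathbb D$ [AFS, Lemma 2.1]. Since $W_{0,r}\le W$, the function $m$ is nondecreasing.

Start at level $v\ge t$ and let $\tau$ be the hitting time of $t$. If $W\ne W_{0,e^{-\tau}}$, then $\mathcal F$ fails for $\omega_{0,e^{-j}}$ for some integer $0\le j\le\tau$. The expected number of $j$ with $t_{0,e^{-j}}$ in a given unit interval is bounded. So (2.1) gives $m(v)\le m(t)+Ce^{-ct}$.

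Apply Lemma 1 under $\mathbb P_{2t}$ to $F=1\{W>e^{\zeta t}\}$, with Lebesgue measure on $B_{1/2}$ and $\rho=\theta=e^{-t/(4Q)}$. By Lemma 2(b), $\int F_{z,r}\,dz=0$ with probability tending to one. Since $t_{z,r}$ has mean $3t/2$ and variance $O(t)$, also $\int P_{\log(1/\theta)}m(t_{z,\rho})\,dz\ge m(t)/2$ with probability tending to one. Hence $m(t)\le Ce^{-t/(8Q)}$.

Thus $\sup_v\mathbb P_v[W>e^{\zeta t}]\le Ce^{-ct}$ for large $t$, with $c$ independent of $\zeta$. This gives all moments. ∎

**Lemma 4 (mean degree).** *There are deterministic $\bar d\in[1,\infty)$ and $c>0$ such that almost surely, for all large $\lambda$ and all 1-Lipschitz $\phi$ supported in $B_{1/2}$,*
$$\Big|\lambda^{-1}\sum_x\deg(x)\phi(x)-\bar d\int\phi\,d\mu\Big|\le\lambda^{-c}.$$

*Proof.* Add the origin to a Poisson process on the $\gamma$-quantum cone, and let $N$ be its degree. By (F5), the law of $N$ does not depend on the intensity. We claim that, uniformly over functions $|g|\le1$ and squares $S\subset B_{0.9}$,
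$$\mathbb E\Big|\lambda^{-1}\sum_{x\in S}g(\deg x)-\mathbb E[g(N)]\,\mu(S)\Big|\le C\lambda^{-c}.\tag{3.2}$$
This is clear for constant $g$, so assume $\mathbb Eg(N)=0$.

Take a grid of squares $S_i$ of side $r=\lambda^{-c'}$, with $c'$ small. Let $A_i=\lambda^{-1}\sum g(\deg x)$, summed over $x\in S\cap S_i$ with $\operatorname{dist}(x,\partial S_i)>r^2$ and $d_x<r^3$. By (2.1), (F3) and Hölder's inequality, the expected number of omitted vertices is $O(\lambda^{1-c})$.

Let $\mathcal G$ be generated by the field off the open grid squares meeting $S$. The $A_i$ are independent given $\mathcal G$. With $p$ as in (F3), the von Bahr–Esseen inequality gives
$$\mathbb E\Big|\sum_i(A_i-\mathbb E[A_i\mid\mathcal G])\Big|^p\le C\sum_i\mathbb E|A_i|^p\le C(r^c+\lambda^{1-p}).$$

Let $Z_i$ be the sign of $\mathbb E[A_i\mid\mathcal G]$. By the Mecke and Girsanov formulas,
$$\mathbb E[Z_iA_i]=\int\mathbb E^z\big[Z_i\,g(\deg z);\,d_z<r^3\big]\,dz.$$
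The integral is over the allowed positions. Under $\mathbb P^z$ the field on $\mathbb D$ is $h-\gamma\log|\cdot-z|$, and $z$ is added as a vertex.

Condition on the field outside $B_{r^2}(z)$, which determines $Z_i$, and rescale this disc to $\mathbb D$. By the proof of Lemma 1 and (F5), the conditional law on $B_r$ is that of a cone plus a constant, up to a total variation error of mean $O(r)$. On such a cone, $|\mathbb E[g(\deg0);d_0<r]|\le\mathbb P[d_0\ge r]$. Hence
$$\sum_i\mathbb E\big|\mathbb E[A_i\mid\mathcal G]\big|\le Cr+\int_S\mathbb P^z[d_z\ge r^3]\,dz=Cr+\lambda^{-1}\mathbb E\#\{x\in S:d_x\ge r^3\}.$$
This proves (3.2).

Take $g(k)=1\{k>\lambda^\zeta\}$. By Lemma 2(a), $\mathbb P[N>\lambda^\zeta]\le C\lambda^{-c}$ for every $\zeta$ and large $\lambda$. So $N$ has all moments. Put $\bar d=\mathbb EN$.

Next take $g(k)=\min(1,k\lambda^{-\zeta})$, and approximate $\phi$ on a grid of side $\lambda^{-c/3}$. Markov's inequality, Borel–Cantelli and Lemma 2(a) prove the lemma along $\lambda_j=j^q$, for a large fixed $q$. Between $\lambda_j$ and $\lambda_{j+1}$, almost surely $O(\lambda_j^{1-1/q})$ points arrive in $B_2$. Each changes $O(\lambda_j^\zeta)$ relevant edges. Taking $\zeta<1/q$ covers all $\lambda$. ∎

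## 4. Deterministic estimates

Let $\mathcal E_A(u,v)=\sum\nabla_eu\,\nabla_ev$, summed over edges with both ends in $A$. Write $\mathcal E_A(u)=\mathcal E_A(u,u)$ and $\mathcal E=\mathcal E_{B_{0.9}}$. A function on vertices is *harmonic in $A$* if it is discrete harmonic at every vertex in $A$. Its oscillation $\operatorname{osc}_Au$ is taken over vertices whose cells meet $A$. Let $\bar u(z)$ be the average of $u$ over the vertices whose cells contain $z$.

Fix a smooth radial probability density $\eta$ supported in $B_{1/4}$. Put $\eta_r=r^{-2}\eta(\cdot/r)$ and $\eta_r^z=\eta_r(\cdot-z)$.

If $\operatorname{mesh}(B_{2R}(z))\le R/20$ and $u$ is harmonic in $B_{3R/2}(z)$, then
$$(\operatorname{osc}_{B_R(z)}u)^2\le CR^{-2}\,\mathfrak m(B_{2R}(z))\,\mathcal E_{B_{3R/2}(z)}(u).\tag{4.1}$$
Indeed, the cells meeting a circle about $z$ form a connected subgraph. An edge at $x$ belongs to it for a set of radii of measure at most $2d_x$. Average the total variation of $u$ on this subgraph over radii in $[R,1.2R]$, and use Cauchy–Schwarz and the maximum principle.

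On $\mathcal F$, if $u$ is harmonic in $B_{3/4}$, then
$$\mathcal E_{B_{1/2}}(u)\le CM\max_{B_{3/4}}u^2.\tag{4.2}$$
This follows from the identity $\mathcal E(\chi u)=\sum_{\{x,y\}}u(x)u(y)(\chi(x)-\chi(y))^2$ for a cutoff $\chi$ supported in $B_{0.7}$.

For a vector field $\psi$ supported in $B_{0.8}$, define the tested current, gradient and defect:
$$J(u,\psi)=\sum_{\{x,y\}}(u(y)-u(x))\int_{[x,y]}\psi\cdot dl,\qquad G(u,\psi)=-\int\bar u\operatorname{div}\psi,\qquad\Theta_\sigma=J-\sigma G.$$
The sum is over edges in $B_{0.9}$. Note that $J(u,\nabla\phi)=\mathcal E(u,\phi)$.

On $\mathcal F$, let $X_\sigma$ be the least constant such that
$$|\Theta_\sigma(u,\psi)|\le X_\sigma\,\mathcal E_{B_{1/2}}(u)^{1/2}\|\psi\|_{C^1}$$
for all $u$ harmonic in $B_{1/2}$ and all $\psi$ supported in $B_{1/4}$. Put $X_\sigma=0$ off $\mathcal F$. This is a local functional, and it is convex in $\sigma$. By Cauchy–Schwarz and (4.1),
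$$X_0\le CM^{1/2},\qquad|X_\sigma-X_{\sigma'}|\le CM^{1/2}|\sigma-\sigma'|.\tag{4.3}$$

Suppose $100\operatorname{mesh}(\mathbb D)<r\le1/20$. By scaling, if $u$ is harmonic in $B_{r/2}(z)$ and $\psi$ is supported in $B_{r/4}(z)$, then
$$|\Theta_\sigma(u,\psi)|\le r\,(X_\sigma)_{z,r}\,\mathcal E_{B_{r/2}(z)}(u)^{1/2}\big(\|\psi\|_\infty+r\|\nabla\psi\|_\infty\big).\tag{4.4}$$
Write a general $\psi$ as $\int\eta_r^z\psi\,dz$ and apply Cauchy–Schwarz. If $u$ is harmonic in the $r$-neighbourhood $A$ of the support of $\psi$, we get
$$|\Theta_\sigma(u,\psi)|\le CR_r\,\mathcal E_A(u)^{1/2}\|\psi\|_{C^1},\qquad R_r^2:=\int_{B_{0.9}}(X_\sigma)_{z,r}^2\,dz.\tag{4.5}$$

**Lemma 5.** *Let $\sigma\in[1/\Lambda,\Lambda]$. Let $\ell$ be small in terms of $\Lambda$, and let $K=\ell^{-\kappa}$ for a small absolute constant $\kappa>0$. Suppose*
$$\operatorname{mesh}(\mathbb D)\le\ell^2,\qquad\sup_{z\in B_{0.9}}\mathfrak m(B_\ell(z))\le K\ell^2,\qquad R_r\le\ell^5\ \text{ for some }r\in(100\operatorname{mesh}(\mathbb D),\ell].\tag{4.6}$$
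*Let $B\subset B_{3/4}$ be a disc of radius at least $1/K$.*

*(a) If $u$ is harmonic in $B_{1/2}$ and $\mathcal E_{B_{1/2}}(u)\le1$, there is $f$ with $\|\nabla f\|_{C^1(B_{0.3})}\le CM^{1/2}$ and $|u-f|\le\ell^{1/20}$ at the vertices in $B_{0.3}$.*

*(b) Let $f$ be $K$-Lipschitz on $\mathbb C$, with $\Delta f=0$ in $B$. If $u$ is harmonic in $B$ and equals $f$ outside $B$, then $|u-f|\le\ell^{1/20}$.*

*(c) Let $u$ vanish outside $B$ and satisfy $\sum_{y\sim x}(u(x)-u(y))=1_{x=x_0}$ in $B$, with $u(x_0)\le K$. Let $f$ be the Dirichlet Green function of $-\sigma\Delta$ in $B$ with pole $x_0$, extended by zero. Then $|u-f|\le\ell^{1/20}$ at the vertices outside $B_{1/K}(x_0)$.*

*Proof.* Write $\lesssim$ for inequality up to a factor $C_\Lambda K^C$. We treat (b) and (c) first. In both cases $\mathcal E(u)\lesssim1$, by energy minimization in (b) and because $\mathcal E(u)=u(x_0)$ in (c).

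Put $o(z)=\operatorname{osc}_{B_\ell(z)}u$. Then
$$o(z)^2\lesssim\mathcal E_{B_{3\ell}(z)}(u)+\ell^2,\tag{4.7}$$
except within $4\ell$ of the pole, where $o\le K$. If $B_{3\ell/2}(z)\subset B$, this is (4.1). Otherwise use the proof of (4.1) with $R=2\ell$. The circle then meets the cell of a vertex outside $B$, and $u=f$ at all such vertices.

Hence $w=(\bar u-f)*\eta_\ell$ satisfies $\|\nabla w\|_{L^2(B_{0.8})}\lesssim1$. Also $|w|\lesssim\ell^2$ outside the $\ell$-neighbourhood of $B$. Let $B^-$ be $B$ with its radius reduced by $2\ell$. Radial integration and Cauchy–Schwarz give
$$\|w\|_{L^1(\partial B^-)}+\|w\|_{L^1(B_{0.8}\setminus B^-)}\lesssim\ell^{1/2}.$$

Define a vector field by $V_j(z)=\Theta_\sigma(u,\eta_\ell^ze_j)$. In $B^-$,
$$\operatorname{div}V=-\mathcal E(u,\eta_\ell^z)-\sigma\Delta(\bar u*\eta_\ell)=-\sigma\Delta w,\tag{4.8}$$
because the discrete and continuous sources agree. By (4.5), $|V|\lesssim\ell^2$ in $B^-$, except within $2\ell$ of the pole. There, Cauchy–Schwarz and $|u|\le K$ give $|V|\lesssim1/\ell$. So $\|V\|_{L^1(B^-)}\lesssim\ell$.

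Green's representation formula in $B^-$ now gives $\|w\|_{L^1(B_{0.8})}\lesssim\ell^{1/2}$. Nash's inequality $\|w\|_{L^2}^2\le C\|w\|_{L^1}\|w\|_{H^1}$ gives $\|w\|_{L^2(B_{0.8})}\lesssim\ell^{1/4}$.

Fix a vertex $x\in B$ as in the statement and put $\rho=\ell^{1/12}$. By averaging over radii in $[\rho,2\rho]$, we can choose a circle $\Gamma$ about $x$ such that $u$ has energy $\lesssim\ell/\rho$ within distance $3\ell$ of $\Gamma$, and
$$\sup_\Gamma w^2\le\rho^{-1}\int_\Gamma w^2+2\int_\Gamma|w||\nabla w|\lesssim\ell^{1/2}\rho^{-2}+\ell^{1/4}\rho^{-1}\lesssim\ell^{1/6}.$$
By (4.7), $|u-f|\lesssim\ell^{1/12}$ at the vertices whose cells meet $\Gamma$. Also $f$ varies by $\lesssim\rho$ inside $\Gamma$. The maximum principle gives $|u(x)-f(x)|\lesssim\ell^{1/12}$, which suffices for small $\kappa$.

For (a), the first identity in (4.8) and (4.5) give $|\Delta(\bar u*\eta_\ell)|\lesssim\ell$ on $B_{0.32}$. Let $f$ be the continuum harmonic function there with the boundary values of $\bar u*\eta_\ell$. Then $|\bar u*\eta_\ell-f|\lesssim\ell$. By (4.1), $f$ has oscillation at most $CM^{1/2}$, which bounds its derivatives on $B_{0.31}$. The same circle argument finishes the proof. ∎

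## 5. Quantitative homogenization

**Theorem 3.** *There is $\sigma_*\in(0,\infty)$ such that $\mathbb E_tX_{\sigma_*}^2\le Ce^{-ct}$ for $t\ge0$.*

For $T\ge0$, say that a function $\sigma:[T,\infty)\to(0,\infty)$ *satisfies $H(\varepsilon,T)$* if it is $\varepsilon$-Lipschitz and $\mathbb E_tX_{\sigma(t)}^2\le\varepsilon^2$ for all $t\ge T$.

**Lemma 6 (starting the iteration).** *There is $\Lambda_0$ such that for each $\varepsilon>0$, some function with values in $[1/\Lambda_0,\Lambda_0]$ satisfies $H(\varepsilon,T)$ for some $T$.*

*Proof.* We first show that
$$\inf_{\sigma\in[1/\Lambda_0,\Lambda_0]}\|X_\sigma\|_2\to0\qquad(t\to\infty).\tag{5.1}$$
It suffices to prove this along a subsequence of any sequence $t\to\infty$. By Lemma 3 and (4.3), bounds in probability suffice.

*Mass bound.* For a square $S\subset B_{0.8}$ and mesh below $r/100$, we have $\mathfrak m(S)\le C\int_{\operatorname{dist}(z,S)<r}M_{z,r}\,dz$. By Lemma 1, the variance of this integral tends to zero as $r\to0$, uniformly in $t$. So there is a constant $C_1$ such that, for every fixed $S$,
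$$\mathbb P_t[\mathfrak m(S)\le C_1|S|]\to1.\tag{5.2}$$
We use this for finitely many squares at a time.

*Correctors.* Let $S_0=[-\frac12,\frac12]^2$ and $l_p(x)=p\cdot x$. Call a vertex *$k$-free* if its cell lies in the interior of a dyadic subsquare of $S_0$ of side $2^{-k}$. For $p\in\{e_1,e_2\}$, let $w^k$ be harmonic at the $k$-free vertices and equal to $l_p$ elsewhere. For small mesh, $|w^k-l_p|\le C2^{-k}$.

For $k'>k$, orthogonality gives
$$\Delta_{k,k'}^2:=\mathcal E(w^{k'}-w^k)=\mathcal E(w^{k'})-\mathcal E(w^k).$$
These energies are at most $M$ on $\mathcal F$. Pass to a subsequence along which $\mathbb E_t[\mathcal E(w^k);\mathcal F]$ converges for every $k$. The limits are increasing and bounded, so
$$\lim_{k\to\infty}\sup_{k'>k}\lim_t\mathbb E_t[\Delta_{k,k'}^2;\mathcal F]=0.\tag{5.3}$$

For a dyadic square $S$ of side $2^{-k}$, let $E(S)$ be the set of edges with a $k$-free end in $S$. Define a matrix $A(S)$ by
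$$q\cdot A(S)p=|S|^{-1}\sum_{e\in E(S)}\nabla_ew^k\,\nabla_el_q.$$
By harmonicity, $|S|\,p\cdot A(S)p$ is the energy of $w^k$ on $E(S)$. This is at most the energy of $l_p$ there. For small mesh, $A(S)=A_{z_S,2^{-k}}$, where $z_S$ is the centre of $S$ and $A=1_{\mathcal F}A(S_0)$ is a local functional.

We have $|A|\le CM$. On $\mathcal F$ we also have $e_1\cdot Ae_1\ge c/M$. Indeed, each horizontal segment across the middle half of $S_0$ yields a path in $E(S_0)$ along which $w^0$ changes by at least $1/2$. Averaging over segments as in (4.1) gives the bound. By the symmetries of the square, $\mathbb E_tA_{z_S,2^{-k}}=\sigma_k(t)I$ for a scalar $\sigma_k(t)$. It lies in a fixed interval $[1/\Lambda_0,\Lambda_0]$ once $t$ is large.

*Testing.* Let $u$ be harmonic in $B_{1/2}$ with energy at most 1 there. Let $\phi$ be supported in $B_{1/4}$ with $\|\phi\|_{C^1}\le1$. Write $\phi_e$ for the average of $\phi$ at the ends of $e$, and put $[u,v]=\sum_e\phi_e\nabla_eu\nabla_ev$.

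Take scales $2^{-k'}\ll\delta\ll\beta\ll2^{-k}$ and put $V=\bar u*\eta_\delta$. The following estimates hold uniformly in $u$ and $\phi$, with probability tending to one as $t\to\infty$. Summing (4.1) over $\delta$-squares and using (5.2) gives
$$\mathcal E_{B_{0.3}}(V)\le C,\qquad\int_{B_{0.3}}(u-V)^2\,d\mathfrak m+\int_{B_{0.3}}(\bar u-V)^2\,dz\le C\delta^2.$$

Since $\mathcal E(u,\phi(l_p-w^k))=0$, we have
$$J(u,\phi p)=[u,l_p]+o(1)=[u,w^k]+O(2^{-k}).$$

Let $\chi$ be a $\beta^{-1}$-Lipschitz cutoff that vanishes within $\beta$ of the $2^{-k}$-grid and equals 1 beyond $2\beta$. Since $\mathcal E(w^k,\phi\chi(u-V))=0$, the part of $[u-V,w^k]$ with weight $\phi\chi$ is $O(\delta/\beta)$. The remaining part is supported near the grid. There $w^{k'}$ has energy $O(2^k\beta)$, by comparison with $l_p$ in each small square. Therefore
$$[u,w^k]=[V,w^{k'}]+O\big(\delta/\beta+(2^k\beta)^{1/2}+\Delta_{k,k'}\big).$$

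Edges with no $k'$-free end contribute $o(1)$ to $[V,w^{k'}]$, by (5.2) on thin strips. Taylor expansion in the squares of side $2^{-k'}$ gives
$$[V,w^{k'}]=\sum_S|S|\,(\phi\nabla V)(z_S)\cdot A(S)p+O_\delta(2^{-k'})+o(1).$$
The fields $\phi\nabla V$ are uniformly Lipschitz for fixed $\delta$. Approximate them by constants on a fixed grid, and apply the variance bound of Lemma 1 on each square of that grid. As $k'\to\infty$, the sum differs by a quantity tending to zero in probability from
$$\sigma_{k'}(t)\int\phi\,p\cdot\nabla V=\sigma_{k'}(t)\,G(u,\phi p)+O(\delta).$$
Now let $t\to\infty$, $k'\to\infty$, $\delta\to0$, $\beta\to0$ and $k\to\infty$, in this order. With (5.3), this proves (5.1).

*Lipschitz choice.* Choose $\varsigma_n\in[1/\Lambda_0,\Lambda_0]$ with $\mathbb E_nX_{\varsigma_n}^2\to0$, and fix $N\ge\Lambda_0/\varepsilon$. The functional $X_\sigma$ depends only on the configuration in $B_{0.95}$. On that disc, $d\mathbb P_t/d\mathbb P_n$ is bounded in $L^2$ for $|t-n|\le N+1$, by Cameron–Martin. Hence $\mathbb E_tX_{\varsigma_n}^2\to0$ uniformly for such $t$. By convexity, $\sigma(t)=N^{-1}\int_t^{t+N}\varsigma_{\lfloor v\rfloor}\,dv$ has the required properties. ∎

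**Lemma 7 (superlinear improvement).** *Let $b=1/240$. For each $\Lambda$ there is $C$ with the following property. Suppose $\varepsilon\le1/C$ and $\sigma:[T,\infty)\to[1/\Lambda,\Lambda]$ satisfies $H(\varepsilon,T)$. Then some $\tilde\sigma$ satisfies $H(\varepsilon^{1+b/10},\,T+C\log(1/\varepsilon))$, and $|\tilde\sigma-\sigma|\le\sqrt\varepsilon$ on its domain.*

*Proof.* Extend $\sigma$ to $\mathbb R$ by the constant $\sigma(T)$. Call an event *overwhelming* if for each $N$ there is $C_N$ such that its $\mathbb P_t$-probability is at least $1-\varepsilon^N$ whenever
$$\varepsilon\le1/C_N\quad\text{and}\quad t\ge T+C_N\log(1/\varepsilon).$$
The constant $C_N$ must not depend on $T$ or on the function $\sigma$. Write $Z\prec y$, or $Z=O_\prec(y)$, if $\{|Z|\le\varepsilon^{-\zeta}y\}$ is overwhelming for every $\zeta>0$. We use this notation for deterministic quantities too.

All scales and bounds $y$ below are at least a fixed power of $\varepsilon$. We use three observations.

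* $M\prec1$, and $\operatorname{mesh}(\mathbb D)\prec\varepsilon^N$ for every $N$.
* $t_{z,r}-t\prec1$. So a bound $F\prec y$ for a local functional implies $F_{z,r}\prec y$, uniformly in $z$.
* For variables with bounded moments of every order, $Z\prec y$ is equivalent to $\|Z\|_p\prec y$ for all $p$. So such bounds survive taking expectations and integrating over $z$.

*Step 1: improving the probability.* Let $X$ be the local functional $X_{\sigma(v)}$, where $v$ is the level of the configuration. Apply Lemma 1 to $X^2$ with $\rho=\theta=\varepsilon^4$. The mean of $X^2$ is bounded at all levels, and is at most $\varepsilon^2$ at levels above $T$. Hence $\int_{B_{0.9}}X_{z,\varepsilon^8}^2\,dz\prec\varepsilon^2$.

Call a deterministic number $\sigma'$ *admissible* if $\sigma'-\sigma(t)\prec\varepsilon$. For such $\sigma'$, (4.3) and the Lipschitz property give $(X_{\sigma'})_{z,r}=X_{z,r}+O_\prec(\varepsilon)$. So (4.5), with $r=\varepsilon^8$, yields $X\prec\varepsilon$. Consequently, at every scale $r$ considered,
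$$X_{\sigma'}\prec\varepsilon,\qquad(X_{\sigma'})_{z,r}\prec\varepsilon.\tag{5.4}$$

It follows that (4.6) is overwhelming for $\sigma(t)$ and $\ell=r=\varepsilon^{1/6}$. Its mass condition comes from a union bound for $M_{z,4\ell}$ over a grid. Thus Lemma 5 applies, with error $\ell^{1/20}=\varepsilon^{2b}$.

From now on let $r\in[\varepsilon^b/e,\varepsilon^b]$.

*Step 2: a local conductivity.* Let $u_p$ be harmonic in $B_{3/4}$ and equal to $l_p$ elsewhere. Define matrices by
$$q\cdot\mathsf Jp=J(u_p,\eta q),\qquad q\cdot\mathsf Gp=G(u_p,\eta q)$$
on $\mathcal F$, and set them to zero off $\mathcal F$. Put $a=\mathsf J\mathsf G^{-1}$ if $|\mathsf G-I|\le1/2$, and $a=0$ otherwise. This is a local functional with $|a|\le CM$. By rotation and reflection invariance, $\mathbb E_ta=m(t)I$ for a bounded scalar function $m$.

Lemma 5(b) gives $u_p-l_p\prec r^2$, so $\mathsf G-I\prec r^2$. By (5.4), $\mathsf J-\sigma'\mathsf G\prec\varepsilon$. Therefore
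$$a-\sigma'I\prec\varepsilon,\qquad\mathsf J-\sigma'\mathsf G=a-\sigma'I+O_\prec(\varepsilon r).\tag{5.5}$$

*Step 3: expanding the defect.* Let $(u,f)$ be a pair as in Lemma 5(a), or the pair $(u_p,l_p)$ with $|p|=1$. Let $\psi$ be supported in $B_{1/4}$ with $\|\psi\|_{C^1}\le1$. We claim that for admissible $\sigma'$, simultaneously for all such $u$ and $\psi$,
$$\Theta_{\sigma'}(u,\psi)=\int\psi(z)\cdot(a_{z,r}-\sigma'I)\nabla f(z)\,dz+O_\prec(\varepsilon r).\tag{5.6}$$

Let $u^z$ be harmonic in $B_{3r/4}(z)$ and equal elsewhere to the first-order Taylor polynomial of $f$ at $z$. On $B_r(z)$, the function $u$ is within $O_\prec(r^2)$ of that polynomial. By the maximum principle, $u-u^z\prec r^2$ there. So (4.2) gives
$$\mathcal E_{B_{r/2}(z)}(u)^{1/2}\le M_{z,r}^{1/2}\,O_\prec(r),\qquad\mathcal E_{B_{r/2}(z)}(u-u^z)^{1/2}\le M_{z,r}^{1/2}\,O_\prec(r^2).$$

In $\Theta_{\sigma'}(u,\eta_r^z\psi)$, first replace $\psi$ by the constant $\psi(z)$, and then replace $u$ by $u^z$. By (4.4), each replacement costs at most $(M^{1/2}X_{\sigma'})_{z,r}\,O_\prec(r)$. By scaling, what remains is exactly
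$$\psi(z)\cdot(\mathsf J-\sigma'\mathsf G)_{z,r}\nabla f(z).$$
Integrating over $z$ and using (5.4) and (5.5) proves (5.6).

*Step 4: the mean conductivity is almost constant.* Apply (5.6) to $u_p$, with $\psi$ a multiple of $\eta q$ and $\sigma'=\sigma(t)$. With (5.5), this gives
$$a=\int\eta(z)\,a_{z,r}\,dz+O_\prec(\varepsilon r).$$
Take expectations and use (2.2). With $s_0=b\log(1/\varepsilon)$,
$$P_sm(t)-m(t)\prec\varepsilon^{1+b}\qquad\text{uniformly for }s\in[s_0,s_0+1].$$

Define $\tilde\sigma=\int_{s_0}^{s_0+1}P_sm\,ds$. Then $\tilde\sigma(t)-m(t)\prec\varepsilon^{1+b}$, and $\tilde\sigma(t)$ is admissible by (5.5). The function $\tilde\sigma$ is smooth with bounded derivative, and
$$\tfrac12\tilde\sigma''-Q\tilde\sigma'=g,\qquad g:=P_{s_0+1}m-P_{s_0}m\prec\varepsilon^{1+b}.$$
The only bounded solution for the derivative is
$$\tilde\sigma'(t)=-2\int_t^\infty e^{-2Q(v-t)}g(v)\,dv\prec\varepsilon^{1+b}.$$
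Hence $m(v)-\tilde\sigma(t)\prec\varepsilon^{1+b}$ whenever $|v-t|=O(\log(1/\varepsilon))$.

*Step 5: averaging the fluctuations.* Apply Lemma 1 to the entries of $a-\tilde\sigma(t)I$, with $\rho=r^{1/3}$ and $\theta=r^{2/3}$. By (5.5), all the norms on its right side are $O_\prec(\varepsilon)$. By Step 4, the conditional means on its left side are $O_\prec(\varepsilon r)$. So for each square $S\subset B_{0.9}$,
$$\int_S(a_{z,r}-\tilde\sigma(t)I)\,dz\prec\varepsilon r^{1/3}.$$

Use (5.6) with the admissible number $\tilde\sigma(t)$, and approximate $\psi$ and $\nabla f$ by constants on squares of side $r^{1/9}$. This gives
$$X_{\tilde\sigma(t)}\prec\varepsilon r^{1/9}+r^{-2/9}\,\varepsilon r^{1/3}+\varepsilon r\le3\varepsilon^{1+b/9}.$$
Passing to the $L^2$ norm proves the lemma. ∎

*Proof of Theorem 3.* Take $\Lambda=2\Lambda_0$ and put $\varepsilon_{n+1}=\varepsilon_n^{1+b/10}$. Choose $\varepsilon_0$ small enough for Lemma 7, and such that $\sum_n\sqrt{\varepsilon_n}\le1/\Lambda$. Lemmas 6 and 7 give functions $\sigma_n$, with values in $[1/\Lambda,\Lambda]$, satisfying $H(\varepsilon_n,T_n)$, where $T_{n+1}=T_n+C\log(1/\varepsilon_n)$.

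Successive terms of the sequence $\sigma_n(T_n)$ differ by $O(\sqrt{\varepsilon_n})$, so it converges to some $\sigma_*$. On $[T_n,T_{n+1}]$ we have $|\sigma_n-\sigma_*|\le C\sqrt{\varepsilon_n}$, and hence $\|X_{\sigma_*}\|_2\le C\sqrt{\varepsilon_n}$ by (4.3). Finally, $\log(1/\varepsilon_n)$ grows geometrically, so $T_{n+1}\le C'\log(1/\varepsilon_n)$. ∎

## 6. Proof of Theorem 1

Put $\alpha=\bar d/(2\sigma_*)$.

### An almost sure bound for all intensities

Apply Lemma 1 to $X_{\sigma_*}^2$, with $\rho=\theta=e^{-\vartheta t}$ for a small constant $\vartheta>0$. By Theorem 3, the integral of the conditional means is at most
$$Ce^{-ct/2}+C\int_{B_{0.9}}\mathbb P_t[t_{z,r}<t/2\mid t_{z,\rho}]\,dz.$$
The last integral has mean $O(e^{-ct/\vartheta})$. Choose $\vartheta$ small and then $p$ large. Markov's inequality gives $R_r^2\le\rho^{1/4}$ outside an event of probability $O(\lambda^{-4})$. So almost surely this bound holds for all large $\lambda_j=j^{1/3}$.

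Given the field, the probability that two points arrive in $\mathbb D$ between $\lambda_j$ and $\lambda_{j+1}$ is $O(j^{-4/3})$. So eventually every $\mathcal P^\lambda\cap\mathbb D$ with $\lambda\in[\lambda_j,\lambda_{j+1}]$ equals its value at one of the endpoints.

Integrating Lemma 2(b) gives $\mathfrak m(B_\ell(z))\le C\lambda^\zeta\ell^2$ for $\ell$ above the mesh. Hence, for every sufficiently small $c>0$, almost surely (4.6) holds with $\sigma=\sigma_*$ and $\ell=\lambda^{-c}$ for all large real $\lambda$.

### Exit positions and exit times

Call a point *regular* if it has a neighbourhood $V$ in which the pathwise bounds of (F3) and (F4) hold at small scales, and in which the following hold for all large $\lambda$. Here $c$ is any exponent below a small deterministic threshold.

* **(R1)** $\operatorname{mesh}(V)\le\lambda^{-c}$.
* **(R2)** Let $B\subset V$ be a disc, and let $x\in B$ be a vertex at distance at least $\lambda^{-c}$ from $\partial B$. The exit distributions from $B$ of $Y$ and $L$, started at $x$, are within Wasserstein distance $\lambda^{-c}$.
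* **(R3)** For the same $B$ and $x$, the mean exit times of $Y_{\lfloor\alpha\lambda\,\cdot\rfloor}$ and $L$ differ by at most $\lambda^{-c}$.

For the field $h$, almost surely every point of $B_{1/4}$ is regular. Indeed, (R1) is Lemma 2(a).

For (R2), approximate a 1-Lipschitz test function within $O(K^{-1/2})$ by a function of $C^2$ norm $O(K^{1/2})$. Replace the latter inside $B$ by its harmonic extension. The result is $K$-Lipschitz, so Lemma 5(b) applies.

For (R3), the mean number of steps is $\sum_yu(y)\deg y$, with $u$ as in Lemma 5(c). By Lemma 2(c), $0\le u\le u(x)\le\lambda^\zeta$ for every $\zeta>0$. Take the exponent of $\ell$ small compared with that of Lemma 4. By Lemma 4 and (F3), the disc $B_{2/K}(x)$ contributes $O(\lambda^{1+\zeta}K^{-c})$ to the sum.

Elsewhere, replace $u$ by $f$ using Lemma 5(c). Then apply Lemma 4 to $f$ multiplied by a cutoff near the pole. The result is
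$$\lambda^{-1}\sum_yu(y)\deg y=\bar d\int f\,d\mu+O(\lambda^{-c}).$$
The mean exit time of $L$ is $2\sigma_*\int f\,d\mu$. This gives (R3).

### Other surfaces

Regularity is a local property and is invariant under Möbius changes of coordinates. It is unaffected by adding a constant to the field, since that only rescales $\lambda$ and time. So almost surely all points are regular for the whole-plane field.

For the sphere we use [AHS1, Theorem 1.2]. After a Haar-distributed Möbius map, the field of the quantum sphere (under its infinite measure) is $h-2Q\log^+|\cdot|$ plus an independent constant. By Cameron–Martin and inversion, all its points are regular. Scaling gives the same for fixed area.

For the cone, Cameron–Martin handles $\mathbb D\setminus\{0\}$. If $z$ is uniform in $B_{1/8}$, Girsanov's formula shows that $h-\gamma\log|\cdot-z|$ is absolutely continuous with respect to $h$ on $\mathbb D$. So $z$ is almost surely regular for this field. Translation invariance of the covariance handles the origin, and (F5) then handles the whole plane.

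### The coupling

Let $U'$ be the 1-neighbourhood of $U$. By compactness, (R1)–(R3) hold uniformly for small discs centred near $\overline{U'}$, with an exponent $c_0>0$. Let $\delta=\lambda^{-c_1}$ with $c_1$ sufficiently small. On the sphere, discs below are spherical caps.

Let $e(z)$ be the mean exit time of $L$ from $B_\delta(z)$, started at $z$. The explicit Green function and (F3) give deterministic $\beta,C_2>0$ with
$$\delta^{C_2}\le e(z)\le\delta^\beta,\qquad|e(z)-e(z')|\le C|z-z'|^\beta.$$
Comparing with discs of radius $2\delta$ and using (R3), the mean exit time of either process from a $\delta$-disc is $O(\delta^\beta)$ from every starting point. By the Markov property, the second moment of each such exit time is at most $C\delta^\beta$ times its mean.

Put $x_0=z_0=x$. At stage $k$, run the time-rescaled walk from $x_k$ until it exits $B_\delta(x_k)$, at $x_{k+1}$. Run $L$ from $z_k$ until it exits $B_\delta(z_k)$, at $z_{k+1}$.

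To couple these pieces, use (R2) to couple $x_{k+1}$ with a uniform point of $\partial B_\delta(x_k)$. Move that point by the translation, or minimal rotation, taking $x_k$ to $z_k$, and let its image be $z_{k+1}$. This isometry moves no point by more than $|x_k-z_k|$. Then sample the two paths given their endpoints.

Put $T=\delta^{-\beta/4}$. Stop at the first $n$ for which
$$\sum_{k<n}e(z_k)\ge T+1,\quad\text{or}\quad z_n\notin U',\quad\text{or}\quad|x_n-z_n|>\lambda^{-c_0/2}.$$
Afterwards run the processes independently. We have $n\le\delta^{-C}$. Each stage increases $|x_k-z_k|$ by at most a nonnegative variable of mean $O(\lambda^{-c_0})$. So the third alternative has probability at most $\delta^{-C}\lambda^{-c_0/2}$.

Let $S_k$ and $S_k'$ be the times used by the two processes in the first $k$ stages. By (R3) and the Hölder bound on $e$, their compensators differ by at most $\delta^{-C}\lambda^{-c_0\beta/2}\le\delta^\beta$ for $k\le n$. (We may take $\beta\le1$.) Their martingale parts have variance at most $C\delta^\beta T$. By Doob's inequality, outside an event of probability $O(\delta^{\beta/4})$, both $S_k$ and $S_k'$ are within $2\delta^{\beta/4}$ of $\sum_{j<k}e(z_j)$ for all $k\le n$.

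By (F4) and a union bound, outside an event of probability $O(\delta)$, $L$ moves at most $\delta^c$ in every time interval of length $10\delta^{\beta/4}$ starting before $T\wedge\tau_U$.

On these events $S_n>T\wedge\tau_U$. Suppose $s\le T\wedge\tau_U$ and $s\in[S_k,S_{k+1})$. The walk at time $s$ is within $\delta$ of $x_k$. Also $|s-S_k'|\le10\delta^{\beta/4}$, so $L_s$ is within $\delta^c$ of $z_k$. Since $|x_k-z_k|\le\lambda^{-c_0/2}$, Theorem 1 follows. ∎

## 7. Proof of Theorem 2

As in [GMS], we place the disk inside a sphere. By the main theorem of [AHS2], an independent $\mathrm{SLE}_{\gamma^2}$ loop cuts a quantum sphere into two quantum disks with free area, conditionally on their common perimeter. By scaling, the value of the perimeter is irrelevant. So we may assume that our disk is a Jordan domain $U$, with its internal metric, in a sphere on which Theorem 1 holds. Its vertices are the vertices of the sphere that lie in $U$.

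Let $\varphi:\overline U\to\overline{\mathbb D}$ be the conformal embedding. By Beurling's estimate,
$$\operatorname{diam}\varphi(A)\le C(\operatorname{diam}A)^{1/2}\qquad\text{for connected }A\subset\overline U.\tag{7.1}$$

Fix a small $\zeta>0$. By (F1), statement (3.1) holds throughout the disk, with $\mathfrak s=\lambda^{-1/4+\zeta}$ and $n=\lambda^{C\zeta}$. Let $Z$ be the set of its vertices within metric distance $10\mathfrak s$ of $\partial U$. It contains all boundary vertices. A vertex of $U\setminus Z$ has its flower in $U$, so it has the same neighbours in the disk and in the sphere.

Choose $\epsilon=\lambda^{-c}$, with $c$ independent of $\zeta$, so that Theorem 1 holds with error $\epsilon$ and metric balls of radius $100\mathfrak s$ have spherical diameter at most $\epsilon$.

**The stopped walk visits $Z$ few times.** From $x\in Z$, follow the cells along a geodesic to $\partial U$. This gives a path to a boundary vertex with at most $n$ edges. Each edge lies on at most $n$ of these paths, and degrees are at most $n$. So every $g$ vanishing at the boundary vertices satisfies
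$$\sum_{x\in Z}\deg(x)g(x)^2\le n^3\sum_e(\nabla_eg)^2.$$

Consider the disk walk observed only on $Z$ and killed at the boundary. It is reversible with respect to the degree, and its Dirichlet form is the energy of the harmonic extension. Its transition matrix is nonnegative, so the inequality above bounds its norm by $1-n^{-3}$. The total degree is $O(\lambda n)$. Hence, from any starting vertex, the probability of more than $n^3\log^2\lambda$ visits to $Z$ is at most $1/\lambda$.

**Excursions from $Z$ are short.** Start from a vertex $x\in U\setminus Z$ within spherical distance $5\epsilon$ of $\partial U$. At each dyadic scale between $1000\epsilon$ and $\sqrt\epsilon$, Brownian motion has conditional probability bounded below of closely following a curve that winds around $x$ and crosses itself transversally. If it does, every curve uniformly within $2\epsilon$ of its path surrounds $B_{5\epsilon}(x)$, and so meets $\partial U$.

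This happens at some scale with probability $1-O(\epsilon^c)$. The Liouville time used has bounded mean, so Theorem 1 applies. Until it hits $Z$, the sphere walk interpolated by geodesics stays in $U$ and agrees with the disk walk. So with probability $1-O(\epsilon^c)$, the walk hits $Z$ before moving a distance $2\sqrt\epsilon$.

Now take $\zeta$ small and use a union bound over the at most $n^3\log^2\lambda+1$ excursions. We obtain:

> Started within $5\epsilon$ of $\partial U$, the stopped disk walk has range of spherical diameter at most $\epsilon^{1/3}$, with probability $1-O(\epsilon^c)$.

The same is true of stopped Brownian motion, by Beurling's estimate.

**The coupling.** Couple the sphere walk with $L$ by Theorem 1. Let the disk walk follow the sphere walk until it hits $Z$, and then continue independently. Let $\tau$ be the first time $L$ is within $3\epsilon$ of $\partial U$. It has bounded mean.

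With probability $1-O(\epsilon)$, the disk walk and $L$ are within $\epsilon$ of each other up to time $\tau$, and the spherical segment joining them lies in $U$. By time $\tau$ the walk has entered the $5\epsilon$-neighbourhood of $\partial U$. Apply the preceding estimate to $L$ at time $\tau$, and to the walk at its own first entrance into that neighbourhood. Outside an event of probability $O(\epsilon^c)$, both remaining paths have diameter at most $\epsilon^{1/3}$. Interpolating the walk by geodesics of the disk and applying (7.1) proves the coupling statement.

**The embedding.** We now work in $\overline{\mathbb D}$. By (7.1), all cells have Euclidean diameter $O(\lambda^{-c})$. Let $\theta_j\in[0,2\pi)$ be the first angle at which $\partial\mathbb D$ meets $H_{x_j}$. The $\theta_j$ are nondecreasing, and $|x_j-e^{i\theta_j}|=O(\lambda^{-c})$.

Use the coupling started from the vertex whose cell contains $0$. The walk ends in $\{x_0,\dots,x_j\}$ exactly when $L$ exits at an angle in $[0,\theta_j]$, unless the coupling fails or $L$ exits within $O(\lambda^{-c})$ of $1$ or $e^{i\theta_j}$. The exit law of $L$ is within $O(\lambda^{-c})$ of uniform in total variation. Thus $2\pi p_j=\theta_j+O(\lambda^{-c})$, and so $\Phi^\lambda(x_j)=x_j+O(\lambda^{-c})$.

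Finally, write $Y_\infty$ and $L_\infty$ for the stopping positions. Uniformly over vertices $x$,
$$\Phi^\lambda(x)=E_x\Phi^\lambda(Y_\infty)=E_xL_\infty+O(\lambda^{-c})=x+O(\lambda^{-c}).$$
Decreasing $c$ absorbs the random constants. ∎
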